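\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\begin{document}

\title[Hilbert identities, real quadrics, and unirationality]
{Remarks on Hilbert identities, real quadrics, and unirationality of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Morin (1940) proved that a general complex hypersurface is unirational
once its dimension is large compared with its degree, and
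Harris, Mazur and Pandharipande (1998) extended this to all smooth hypersurfaces.
Their method starts from a large linear subspace,
whereas a real hypersurface of even degree need not contain a line.
We generalize the method by admitting quadrics,
such as the spheres that Hilbert identities place on Fermat hypersurfaces.
A variational argument is used to find such quadrics
on arbitrary smooth real complete intersections of large dimension.
It follows that, over a real closed field or a number field,
a smooth complete intersection of large dimension is unirational
if and only if it has a point over every real closure of the field.
\end{abstract}

\maketitle

\section{Introduction} \label{sect1}

Let $K$ be a field of characteristic zero.
An irreducible variety $X$ over $K$ is called {\it $K$-unirational} if
there is a dominant rational map from an affine space to $X$ that is defined over $K$.
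Given a smooth projective variety that is unirational over the algebraic closure $\overline K$,
an old problem asks when it is $K$-unirational.
The existence of a $K$-point is necessary.
It is also sufficient for smooth quadrics, and for smooth cubic hypersurfaces
of dimension at least two~\cite{K02}.
In what follows $X \subset \PP^n$ is a complete intersection of
$r$ hypersurfaces whose degrees lie between $2$ and $d$,
and $n$ is large in terms of $r$ and $d$.

Over an algebraically closed field such varieties are a classical source of unirationality.
Morin~\cite{M40} treated general hypersurfaces, and
Predonzan~\cite{P49} general complete intersections; see also~\cite{PS92}.
Harris, Mazur and Pandharipande~\cite{HMP98} proved that every smooth hypersurface
of large dimension is unirational, and
Beheshti and Riedl~\cite{BR21} showed that $n \ge 2^{d!}$ is enough.
These proofs begin with a large linear subspace of $X$.
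Such a subspace can be found over a totally imaginary number field~\cite{B45,P49b},
and over any number field when the degrees are odd~\cite{B57}.
However, for even $d$ the hypersurface
\begin{equation}
\label{eq:Fermat}
x_1^d + \cdots + x_n^d = x_0^d
\end{equation}
contains no real line, whatever the value of $n$.

Other methods give less than unirationality in this situation.
The circle method yields many rational points~\cite{B62,S97,FM17},
and deformation theory yields many real rational curves~\cite{K99,W26},
but neither provides a parametrization by several variables.
Beraldo's recent proof of Lang's conjecture~\cite{B26} concerns function fields
that cannot be ordered, and so does not apply to $\R(t_1, \ldots, t_N)$.
To our knowledge, it has been open even for $d = 4$ whether
every smooth real hypersurface of large dimension with a real point is $\R$-unirational.

The hypersurface (\ref{eq:Fermat}) does contain large spheres.
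Namely, a {\it Hilbert identity}
\begin{equation}
\label{eq:Hilbert}
\langle y, y \rangle^{d/2} = \sum_{i=1}^n \langle r_i, y \rangle^d
\end{equation}
maps the unit sphere linearly into the part $x_0 = 1$ of (\ref{eq:Fermat}).
Identities of this kind go back to Hilbert~\cite{H09} and are equivalent to
spherical cubature formulae~\cite{LV93,R92}.
Nozaki and Sawa~\cite{NS} use the equivalence to construct identities, and they
rule out designs by exhibiting a harmonic polynomial that is positive at all the proposed points.
Hilbert identities enter below:
the spheres take the place of linear subspaces.
A trace argument resembling their obstruction, applied at a maximum of a suitable function, shows that the spheres exist.

We have three goals.
The first is to extend the Morin method from linear subspaces to quadrics, over any field of characteristic zero.
The second is to find the required quadrics on every smooth real complete intersection
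of large dimension that has a real point.
The third and main goal is to deduce the following answer to the problem above (Theorem~\ref{thm:main}).
If $K$ is a real closed field or a number field, $X$ is smooth, and
$n$ exceeds a bound depending only on $r$ and $d$, then
$X$ is $K$-unirational exactly when it has a point over every real closure of $K$.
For real closed fields the condition $n \ge (r+3)^{3 \cdot d!}$ suffices.

The plan is as follows.
Section~2 collects notation and known facts.
Section~3 generalizes the Morin method, and
Section~4 constructs real quadrics.
In Section~5 we prove the main theorem and extend it to singular varieties.
In Section~6 we return to (\ref{eq:Fermat}), where
Hilbert identities give a direct proof over $\Q$.

\section{Preliminaries} \label{sect2}

\subsection{Notation}

All fields have characteristic zero, and
dimensions of algebraic sets are taken over the algebraic closure.
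For a vector space $V$, let $\HH_j(V)$ be the space of forms of degree $j$ on $V$.
It is spanned by the $j$th powers of linear forms.
We write $\partial_v f$ for the derivative of $f$ in the direction $v$, and
$Df(x) \in V^*$ for its differential at $x$.
For a vector $x$ with coordinates in an extension of $K$,
the field generated by these coordinates is denoted by $K(x)$.

Fix $r \ge 1$ and $d \ge 2$. Define
\begin{equation}
\label{eq:k}
k_1 = 3, \qquad k_j = k_{j-1} + r \binom{k_{j-1} + j - 3}{j-2} \quad (j \ge 2),
\end{equation}
and put
\begin{equation}
\label{eq:const}
k = k_d, \quad \Delta = r \binom{k+d-2}{d-1}, \quad m = \Delta + 3r, \quad
n_{\R} = m + r \binom{m+d-1}{d-1}.
\end{equation}

\begin{lemma}
\label{lem:size}
We have $n_{\R} \le (r+3)^{3 \cdot d!}$.
\end{lemma}
\begin{proof}
Let $b = r+3$, $e_2 = 1$ and $e_j = 1 + (j-2) e_{j-1}$, so that
$e_j = (j-2)! \sum_{i=0}^{j-2} 1/i! < 3 (j-2)!$.
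Since $k_2 = b$ and $k_j \le b k_{j-1}^{j-2}$ for $j \ge 3$, we get $k \le b^{e_d}$.
Next, $r \le k$ gives $m \le b k^{d-1} \le b^{e_{d+1}}$.
Finally $m \ge d$, whence $\binom{m+d-1}{d-1} \le \binom{m+d-1}{d} \le m^d$ and
$n_{\R} \le b m^d \le b^{e_{d+2}}$.
\end{proof}

\subsection{Spherical designs}

The standard basis $e_1, \ldots, e_m$ of $\R^m$, with equal weights,
is a cubature formula of index $2$ on the unit sphere, and
the points $\pm e_a$ form a spherical $2$-design.
The associated Hilbert identity is
\begin{equation}
\label{eq:index2}
\langle y, y \rangle = \sum_{a=1}^m \langle e_a, y \rangle^2 .
\end{equation}
The following lemma resembles the simplest case of the obstruction in~\cite[Lemma 5.2]{NS}.

\begin{lemma}
\label{lem:NS}
A harmonic quadratic form on $\R^m$ cannot be positive at every point of a spherical $2$-design.
\end{lemma}
\begin{proof}
Its mean over the design equals its mean over the sphere, which is zero.
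\end{proof}

\subsection{A dimension estimate}

The next lemma is a standard device; compare~\cite{B62}.

\begin{lemma}
\label{lem:dim}
Let $\phi : W \to W'$ be a polynomial map of degree at most $e \ge 1$ between vector spaces,
let $\phi_e$ be its homogeneous part of degree $e$, and let $U \subset W$ be a subspace.
If $\dim (U \cap \phi_e^{-1}(0)) \le b$, then
$\phi^{-1}(0)$ has codimension at least $\dim U - b$ in $W$.
\end{lemma}
\begin{proof}
The zero set $C$ of $t^e \phi(x/t)$ is a cone in a space of dimension $\dim W + 1$.
It meets $U \times \{0\}$ in dimension at most $b$.
Every component of $C$ contains the origin, so
$\dim C \le b + \dim W + 1 - \dim U$.
Moreover $\dim \phi^{-1}(0) \le \dim C - 1$.
\end{proof}

\subsection{Theorems of Brauer and Birch}

The following two results are used only for number fields.
The first is Brauer's theorem~\cite{B45}, combined with Birch's bound~\cite{B64}
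for diagonal forms, which is independent of the local field.

\begin{theorem}[\cite{B45,B64}]
\label{thm:Brauer}
Given $s, d, m$, there is an integer $B$ with the following property.
Let $F$ be $\mathbb{C}$ or a finite extension of some $\Q_p$.
Then any $s$ forms of degrees between $1$ and $d$ on an $F$-vector space of dimension at least $B$
vanish on a common subspace of dimension $m$.
\end{theorem}

\begin{theorem}[\cite{B62,S97,FM17}]
\label{thm:Birch}
Given $s, d$, there is an integer $C$ with the following property.
Let $K$ be a number field, and consider at most $s$ forms of degrees between $2$ and $d$
on a $K$-vector space $W$.
Assume that their differentials are linearly independent
outside an algebraic set of codimension at least $C$ in $W$.
Assume also that, for every place $v$, a common zero $T_v \in W \otimes K_v$ is given
at which the differentials are linearly independent.
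Then there are common zeros in $W$ that are arbitrarily close to $T_v$
at all archimedean places $v$ simultaneously.
\end{theorem}

Theorem~\ref{thm:Birch} is the qualitative content of the asymptotic formula
of Frei and Madritsch~\cite[Theorem 1.1]{FM17}, taken for a small box
around a multiple of the given archimedean zeros.
The numerical hypotheses there hold when $C$ is large, and
the nonsingular local zeros make the singular series and the singular integral positive.

\section{Generalizing the Morin method} \label{sect3}

In this section $K$ is arbitrary.

\begin{definition}
Let $f_1, \ldots, f_s$ be forms of positive degrees $d_1, \ldots, d_s$ on a $K$-vector space $V$.
A linear map $T : L \to V$ is {\it regular} for these forms if the linear map
\[
\rho_T : V \longrightarrow \bigoplus_{i=1}^s \HH_{d_i - 1}(L), \qquad
z \longmapsto \big( (\partial_z f_i) \circ T \big)_i
\]
is surjective. A subspace is regular if its inclusion map is.
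\end{definition}

Regularity is a Zariski open condition, unaffected by field extensions.
The derivative of the map
\begin{equation}
\label{eq:Psi}
\Psi : T \longmapsto (f_i \circ T)_i \in \bigoplus_{i=1}^s \HH_{d_i}(L)
\end{equation}
in the direction $y \mapsto u(y) z$, where $u \in L^*$, equals $u \cdot \rho_T(z)$.
Hence $\Psi$ is a submersion at every regular $T$.

\begin{theorem}
\label{thm:criterion}
Let $f_1, \ldots, f_r$ be forms of degrees between $2$ and $d$ on $V$
that define an irreducible variety $X \subset \PP(V)$ of codimension $r$.
Assume that there are a nondegenerate isotropic quadratic form $Q$ on $K^k$, where $k = k_d$,
and a regular map $T : K^k \to V$ such that $Q$ divides every $f_i \circ T$.
Then $X$ is $K$-unirational.
\end{theorem}

The theorem rests on the following proposition.
Its proof is the induction of Morin and Predonzan (cf.~\cite{PS92}), in which
we carry along one extra quadratic equation that does not vanish on the linear subspace.

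\begin{proposition}
\label{prop:Morin}
Let $j \ge 1$ and $0 \le s \le r$.
Let $f_1, \ldots, f_s$ be forms of degrees $1 \le d_i \le j$, and $q$ a quadratic form,
on a $K$-vector space $V$ of dimension $N$.
Assume that $L \subset V$ is a regular subspace for $f_1, \ldots, f_s$ of dimension $k_j$,
that every $f_i$ vanishes on $L$, and that $q|_L$ is nondegenerate and isotropic.
Then there are a finitely generated purely transcendental extension $K'/K$ and
$x \in V \otimes K'$ such that
\[
q(x) = f_1(x) = \cdots = f_s(x) = 0, \qquad \trdeg_K K(x) \ge N - s - 1.
\]
\end{proposition}
\begin{proof}
We use induction on $j$, for all fields at once.
By regularity, the linear forms among the $f_i$ are independent, and
$L$ stays regular for the other forms on their common kernel.
Passing to this kernel does not change $N - s$, so we may assume that no $f_i$ is linear.
If now $s = 0$, as is always the case for $j = 1$, then
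$q = 0$ is an irreducible quadric cone with a smooth $K$-point.
It is therefore rational, and we take its generic point.

Let $s \ge 1$ and $2 \le d_i \le j$. Write $l = k_j$, $l' = k_{j-1}$ and $V = L \oplus M$.
As the $f_i$ vanish on $L$, so do their derivatives in directions of $L$. Thus
\[
\rho : M \longrightarrow \bigoplus_i \HH_{d_i-1}(L), \qquad
z \longmapsto (\partial_z f_i|_L)_i
\]
is surjective.
Let $\mathcal{T}$ be the variety of linear maps $\tau : K^{l'} \to L$ such that
$q(\tau e_1) = 0$ and $q \circ \tau$ is nondegenerate.
It is a nonempty open subset of $\{q|_L = 0\} \times L^{l'-1}$, and
it is smooth and rational over $K$. Put
\[
I = \{ (\tau, z) \in \mathcal{T} \times M \mid \rho(z) \circ \tau = 0 \}.
\]
Every $\tau \in \mathcal{T}$ is injective, so the linear map $z \mapsto \rho(z) \circ \tau$ is onto
$\bigoplus_i \HH_{d_i-1}(K^{l'})$.
Hence $I$ is a vector bundle over $\mathcal{T}$, and
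its function field $K_1$ is purely transcendental over $K$.

We claim that $I \to M$ is dominant and that, at the generic point $(\tau, z)$ of $I$,
the map $\tau$ is regular for the forms $\rho(z)$ on $L$.
Fix $\tau \in \mathcal{T}(K)$, and let $L''$ be the orthogonal complement of its image in $L$ with respect to $q$.
By (\ref{eq:k}) there is a linear surjection
\[
\sigma = (\sigma_i)_i : L'' \longrightarrow \bigoplus_i \HH_{d_i - 2}(K^{l'}).
\]
Define forms $G_i$ of degree $d_i - 1$ on $L$ by $G_i(\tau y + v) = \sigma_i(v)(y)$ for $v \in L''$,
and choose $z \in M$ with $\rho(z) = (G_i)_i$.
Then $(\tau, z) \in I$, and $\tau$ is regular for the $G_i$ because $(\partial_v G_i) \circ \tau = \sigma_i(v)$.
Every linear map $\dot\tau : K^{l'} \to L''$ is tangent to $\mathcal{T}$ at $\tau$, and
$(\dot\tau, \dot z)$ is tangent to $I$ if
\[
\rho(\dot z) \circ \tau + \sum_{a=1}^{l'} y_a \, \sigma(\dot\tau e_a) = 0 .
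\]
This equation can be solved for $\dot\tau$, whatever $\dot z \in M$ is.
So $I \to M$ is a submersion at $(\tau, z)$, and the claim follows.

From now on let $(\tau, z)$ be the generic point of $I$. By the claim, $\trdeg_K K(z) = N - l$.
Define forms on $(L \otimes K_1) \oplus K_1$ by
\[
f_i(y + t z) = t \, g_i(y, t), \qquad q_1(y, t) = q(y + t z).
\]
Then $g_i$ has degree $d_i - 1$, and $(g_i(\cdot, 0))_i = \rho(z)$.
Thus the image of $\tau$ satisfies the assumptions of the proposition
for $g_1, \ldots, g_s$ and $q_1$, with $j - 1$ in place of $j$.
By induction there is a common zero $(y, t)$ of these forms,
over a finitely generated purely transcendental extension $K'$ of $K_1$, such that
\begin{equation}
\label{eq:trdeg}
\trdeg_{K_1} K_1(y, t) \ge l - s .
\end{equation}
Since $z$ is generic over $K$ and $\rho$ is surjective, $\rho(z)$ is a generic tuple of forms on $L$.
As $l > s + 1$, the set $\{ q = 0, \ \rho(z) = 0 \}$ in $L$ has dimension $l - s - 1$.
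So (\ref{eq:trdeg}) forces $t \ne 0$.

The vector $x = y + t z$ is a common zero of $q$ and the $f_i$.
Its components in $L$ and $M$ are $y$ and $tz$, whence $K(x, t) = K(z, y, t)$.
By (\ref{eq:trdeg}) and $K(z) \subset K_1$, this field has transcendence degree
at least $(N - l) + (l - s)$ over $K$.
Therefore $\trdeg_K K(x) \ge N - s - 1$.
\end{proof}

\noindent
{\it Proof of Theorem~\ref{thm:criterion}}.
Let $N = \dim V$. On $V \oplus K^k$ consider the forms
\[
F_i(x, y) = f_i(x + Ty) - f_i(Ty), \qquad q(x, y) = Q(y).
\]
The $F_i$ vanish on $L = 0 \oplus K^k$.
This subspace is regular for them, since the derivative of $F_i$ in the direction $(z, 0)$
restricts on $L$ to $(\partial_z f_i) \circ T$.
Proposition~\ref{prop:Morin} gives a common zero $(x, y)$ of $q$ and the $F_i$,
over a finitely generated purely transcendental extension $K'/K$, with
$\trdeg_K K(x, y) \ge N + k - r - 1$.

Put $p = x + Ty$. From $Q(y) = 0$ we get $f_i(Ty) = 0$, and so $f_i(p) = 0$.
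Also $K(x, y) = K(p, y)$ and $\trdeg_K K(y) \le k - 1$, whence $\trdeg_K K(p) \ge N - r$.
Thus $p$ is a generic point of the cone over $X$, and the function field of $X$ embeds in $K'$.
$\Box$

\section{Quadrics arising from a variational argument} \label{sect4}

In this section $f_1, \ldots, f_r$ are forms of degrees $2 \le d_i \le d$
on a $K$-vector space $V$ of dimension $N = n + 1 > m$, and they define a smooth complete intersection $X$.
In other words, the $Df_i$ are linearly independent at every nonzero point of
the cone $\widehat X = \{f_1 = \cdots = f_r = 0\}$.
The cone is geometrically irreducible of dimension $N - r$.
Our aim is the following theorem.

\begin{theorem}
\label{thm:real}
Let $K$ be real closed, $n \ge n_{\R}$ and $X(K) \ne \emptyset$.
Then there is a regular map $T : K^k \to V$ such that every $f_i \circ T$ is divisible by
\begin{equation}
\label{eq:Q}
Q = - y_0^2 + y_1^2 + \cdots + y_{k-1}^2 .
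\end{equation}
\end{theorem}

The idea is to find on $X$ a sphere of radius zero, that is,
a quadric cone whose only real point is its vertex, and then to inflate it.

\subsection{Regular maps}

Here $K$ is still arbitrary.

\begin{lemma}
\label{lem:regular}
(i) The maps that are not regular form a subset of codimension at least $N - r - \Delta$
in ${\rm Hom}(K^k, V)$. \\
(ii) There is a dense Zariski open subset $\widehat X^\circ$ of $\widehat X$ over $\overline K$
with the following property.
If $x \in \widehat X^\circ$ is a $K$-point and $E \subset V$ is a subspace of dimension $m$, then
\[
T(y_0, y') = y_0 x + T' y'
\]
is regular for all $T'$ in a dense Zariski open subset of ${\rm Hom}(K^{k-1}, E)$.
\end{lemma}
\begin{proof}
We work over $\overline K$.
Let $c = (c_i)_i$ be a nonzero vector supported on indices with a common value of $d_i$.
The zero set of $\sum_i c_i Df_i$ is a cone that meets $\widehat X$ only at the origin. Hence
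\begin{equation}
\label{eq:sing}
\dim \Big\{ v \in V \ \Big| \ \sum_i c_i Df_i(v) = 0 \Big\} \le r .
\end{equation}
A map $T$ fails to be regular exactly when there are linear functionals
$\ell_i$ on $\HH_{d_i - 1}(K^k)$, not all zero, such that
\[
\phi_\ell(T) := \sum_i \ell_i (Df_i \circ T) \in V^*
\]
vanishes. Here $\ell_i$ is applied to each component of the $V^*$-valued form $Df_i \circ T$.
Up to scalars, $\ell = (\ell_i)_i$ varies in a projective space of dimension less than $\Delta$.

(i) Fix $\ell$, and let $e$ be the largest $d_i - 1$ with $\ell_i \ne 0$.
Choose a linear form $u$ such that the numbers $c_i = \ell_i(u^e)$, for $d_i - 1 = e$, are not all zero.
At the map $y \mapsto u(y) v$, the part of degree $e$ of $\phi_\ell$ takes the value $\sum c_i Df_i(v)$.
By (\ref{eq:sing}) and Lemma~\ref{lem:dim}, the zero set of $\phi_\ell$ has codimension at least $N - r$.
Letting $\ell$ vary, we obtain (i).

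(ii) Write
\[
Df_i(x + t v) = \sum_{j=0}^{d_i - 1} t^j \, \Gamma_{i,j}(x, v).
\]
Then $\Gamma_{i,j}$ has bidegree $(d_i - 1 - j, j)$, and
$\Gamma_{i,j}(v, v) = \binom{d_i-1}{j} Df_i(v)$.
For a nonzero vector $c$ indexed by the $i$ with $d_i > j$, let $\Gamma_{c,j} = \sum_i c_i \Gamma_{i,j}$.
We apply Lemma~\ref{lem:dim} to $\Gamma_{c,j}$, with the diagonal of $V \times V$ as $U$.
By (\ref{eq:sing}), the zero set of $\Gamma_{c,j}$ has dimension at most $N + r$.
So the triples $(x, v, [c])$ with $\Gamma_{c,j}(x, v) = 0$ form a set of dimension at most $N + 2r - 1$.
Since $\dim \widehat X = N - r$, there is a dense open set $\widehat X^\circ \subset \widehat X$ such that
\begin{equation}
\label{eq:fibre}
\dim \{ v \in V \mid \Gamma_{c,j}(x, v) = 0 \} \le 3r - 1
\qquad \text{for all $x \in \widehat X^\circ$ and all $j$, $c$.}
\end{equation}

Fix $x \in \widehat X^\circ$ and $\ell \ne 0$, and regard $\phi_\ell$ as a function of $T'$. We have
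\[
Df_i(y_0 x + T' y') = \sum_j y_0^{d_i - 1 - j} \, \Gamma_{i,j}(x, T' y').
\]
Let $j$ be the largest integer such that some $\ell_i$ is nonzero on
$y_0^{d_i-1-j} \HH_j(K^{k-1})$. Then $\phi_\ell$ has degree at most $j$ in $T'$.
Choose a nonzero linear form $u(y')$ such that the numbers $c_i = \ell_i(y_0^{d_i-1-j} u^j)$ are not all zero.
At the map $y' \mapsto u(y') v$ with $v \in E$, the part of degree $j$ of $\phi_\ell$ equals $\Gamma_{c,j}(x, v)$.
If $j = 0$, then $\phi_\ell$ is a constant, which is nonzero by (\ref{eq:fibre}).
If $j \ge 1$, then its zero set has codimension at least $m - (3r - 1) > \Delta$,
by (\ref{eq:fibre}) and Lemma~\ref{lem:dim}.
Hence the union of these zero sets over all $\ell$ is not dense.
\end{proof}

\subsection{Spheres of radius zero}

Lemma~\ref{lem:NS} is used in the next proposition.

\begin{proposition}
\label{prop:null}
Let $g_1, \ldots, g_s$ be forms of positive degrees $\delta_1, \ldots, \delta_s$ on $\R^N$, and assume that
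\[
N > \sum_{i=1}^s \binom{m + \delta_i - 2}{\delta_i - 1}.
\]
Then there is a nonzero linear map $S : \R^m \to \R^N$ such that
$\langle y, y \rangle$ divides every $g_i(Sy)$.
\end{proposition}
\begin{proof}
Let $A = \bigoplus_j A_j$ be the graded ring $\R[y_1, \ldots, y_m]/(\langle y, y \rangle)$.
Choose an inner product on $\bigoplus_i A_{\delta_i}$, and
let $\Phi(S)$ be the class of $(g_i \circ S)_i$ in this space.
We give ${\rm Hom}(\R^m, \R^N)$ the Hilbert--Schmidt norm.

Suppose that $\Phi$ vanishes only at $S = 0$. Then, for large $\Lambda > 0$, the function
\[
\psi(S) = \| S \|^2 - \Lambda \| \Phi(S) \|^2
\]
is negative on the unit sphere.
As $\psi(0) = 0$, the maximum of $\psi$ on the unit ball is attained at an interior point $S$.
By the assumption on $N$, there is a unit vector $v \in \R^N$ with
$(\partial_v g_i) \circ S = 0$ for all $i$.
Let $w = (\frac12 (\partial_v^2 g_i) \circ S)_i$.
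For $u \in \R^m$, define $S_u(y) = \langle u, y \rangle v$. Taylor's formula gives
\[
\Phi(S + t S_u) = \Phi(S) + t^2 \langle u, y \rangle^2 w + O(t^3).
\]
Thus the coefficient of $t^2$ in $\psi(S + t S_u)$ is
\[
\langle u, u \rangle - 2 \Lambda \, p(u), \qquad \text{where} \quad
p(u) = \big\langle \Phi(S), \, \langle u, y \rangle^2 w \big\rangle .
\]
At a maximum this coefficient is not positive, so the quadratic form $p$ is positive at every $u \ne 0$.
On the other hand, (\ref{eq:index2}) gives
\[
\sum_{a=1}^m p(e_a) = \big\langle \Phi(S), \, \langle y, y \rangle w \big\rangle = 0,
\]
because $\langle y, y \rangle = 0$ in $A$.
So $p$ is harmonic, contrary to Lemma~\ref{lem:NS}.
\end{proof}

\begin{remark}
Testing an extremum along the kernel of a differential is familiar from
low-rank semidefinite optimization; see~\cite{BM03} and especially~\cite{BSVZ}.
Proposition~\ref{prop:null} produces a point over the function field of a quadric without real points.
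In this respect it is a relative of Beraldo's theorem~\cite{B26}, but
here the coordinates of the point are linear forms, which is essential for us.
\end{remark}

\subsection{Spheres of positive radius}

We can now inflate the cone.

\bigskip
\noindent
{\it Proof of Theorem~\ref{thm:real}}.
For fixed $N$ and $d_1, \ldots, d_r$ the theorem is a first-order statement about $K$.
By the Tarski--Seidenberg principle we may assume that $K = \R$ and $V = \R^N$.

Since $\widehat X$ is irreducible and has a smooth real point, its real points are Zariski dense.
Choose a real point $x \in \widehat X^\circ$, and write
\begin{equation}
\label{eq:Taylor}
f_i(y_0 x + v) = \sum_{j=1}^{d_i} y_0^{d_i - j} f_{i,j}(v),
\end{equation}
where $f_{i,j}$ is a form of degree $j$.
We apply Proposition~\ref{prop:null} to the $f_{i,j}$ together with $\langle v, v \rangle$.
This is possible because
\[
m + r \sum_{j=1}^d \binom{m+j-2}{j-1} = n_{\R} < N .
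\]
The resulting map $S \ne 0$ satisfies $\langle Sy, Sy \rangle = c \langle y, y \rangle$ with $c > 0$,
so it is injective.
By Lemma~\ref{lem:regular}~(ii), applied to the image of $S$,
there is an injective linear map $\theta : \R^{k-1} \to \R^m$ such that
\[
T_0(y_0, y') = y_0 x + S \theta y'
\]
is regular.
The quadratic form $Q_0(y') = \langle \theta y', \theta y' \rangle$ is positive definite, and
by (\ref{eq:Taylor}) there are forms $h_i$ with $f_i \circ T_0 = Q_0 h_i$.

The map $\Psi$ of (\ref{eq:Psi}) is a submersion at $T_0$.
Therefore, for every small $\varepsilon > 0$, there is a map $T$ near $T_0$ with
\[
f_i \circ T = (Q_0 - \varepsilon y_0^2) \, h_i \qquad (1 \le i \le r).
\]
Being near $T_0$, it is regular.
A linear change of the variables $y_0, y'$ turns $Q_0 - \varepsilon y_0^2$ into (\ref{eq:Q}).
$\Box$

\begin{remark}
Dol'nikov and Karasev~\cite{DK11} proved the Gromov--Milman conjecture, that
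a real form of even degree in sufficiently many variables is a multiple of a power of
$\langle y, y \rangle$ on a large subspace.
Their theorem, whose proof also involves Hilbert identities, is the closest earlier result
on spheres in real hypersurfaces that we know.
It comes with no explicit bound on the number of variables, and we do not use it.
\end{remark}

\section{Unirationality over real closed fields and number fields} \label{sect5}

We are ready for the main theorem.

\begin{theorem}
\label{thm:main}
Let $X \subset \PP^n$ be a smooth complete intersection over $K$ of $r$ hypersurfaces
of degrees between $2$ and $d$. \\
(i) Let $K$ be real closed, and let $n \ge n_{\R}$; for instance, $n \ge (r+3)^{3 \cdot d!}$.
Then $X$ is $K$-unirational if and only if $X(K) \ne \emptyset$. \\
(ii) There is an integer $n_{\Q}$, depending only on $r$ and $d$, with the following property.
Let $K$ be a number field, and let $n \ge n_{\Q}$.
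Then $X$ is $K$-unirational if and only if $X(K_v) \ne \emptyset$ for every real place $v$ of $K$.
\end{theorem}
\begin{proof}
A $K$-unirational variety has a dense set of $K$-points, so the conditions are necessary.
Part (i) follows from Theorems~\ref{thm:real} and~\ref{thm:criterion} and Lemma~\ref{lem:size}.

For (ii), we keep the notation of Section~4.
Let $Q$ be the form (\ref{eq:Q}), which is nondegenerate and isotropic over $K$.
For $T \in {\rm Hom}(K^k, V)$, let $\Theta(T)$ be the class of $(f_i \circ T)_i$ in
\[
\bigoplus_{i=1}^r \HH_{d_i}(K^k) / Q \, \HH_{d_i - 2}(K^k).
\]
By Theorem~\ref{thm:criterion} it is enough to find a regular zero of $\Theta$ over $K$.

In bases of the summands, $\Theta$ is a system of forms in $T$ of degrees between $2$ and $d$,
whose number is bounded in terms of $r$ and $d$.
Since $\Psi$ is a submersion at every regular map, so is $\Theta$.
By Lemma~\ref{lem:regular}~(i), the differentials of the system are thus linearly independent
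outside a set of codimension at least $N - r - \Delta$.
For large $n$, the first assumption of Theorem~\ref{thm:Birch} is satisfied.

We next find a regular zero $T_v$ of $\Theta$ over every completion $K_v$.
For real $v$ it is given by Theorem~\ref{thm:real}.
Let $v$ be complex or finite.
For large $n$, Theorem~\ref{thm:Brauer} shows that $X(K_v) \ne \emptyset$.
By the implicit function theorem the $K_v$-points are Zariski dense in $\widehat X$,
so $\widehat X^\circ$ has a $K_v$-point $x$.
Using Theorem~\ref{thm:Brauer} again, we find a subspace $E \subset V \otimes K_v$ of dimension $m$
on which all the forms $f_{i,j}$ of (\ref{eq:Taylor}) vanish.
Lemma~\ref{lem:regular}~(ii) gives a regular map $T_v(y_0, y') = y_0 x + T' y'$ with $T'$ taking values in $E$.
Then $f_i \circ T_v = 0$ for all $i$.

Theorem~\ref{thm:Birch} now yields a zero $T$ of $\Theta$ over $K$ that is
as close as we like to $T_v$ at the archimedean places.
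Such a $T$ is regular.
All the lower bounds imposed on $n$ depend only on $r$ and $d$.
\end{proof}

Smoothness can be relaxed. Let $n_0$ denote $n_{\R}$ if $K$ is real closed, and
$n_{\Q} \ge n_{\R}$ if $K$ is a number field. We give the empty set the dimension $-1$.

\begin{corollary}
\label{cor:singular}
Let $X \subset \PP^n$ be a complete intersection over $K$ of $r$ hypersurfaces of degrees between $2$ and $d$,
whose singular locus has dimension less than $n - n_0$.
Then $X$ is $K$-unirational if and only if it has a smooth point over every real closure of $K$.
\end{corollary}
\begin{proof}
Necessity is clear as before.
The variety $X$ is normal and geometrically connected, hence irreducible.
By Bertini's theorem, a general linear subspace $P \subset \PP^n$ of dimension $n_0$
cuts $X$ in a smooth complete intersection.
Over each real closure, the subspaces that meet $X$ transversally at some smooth real point
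form a nonempty open set in the order topology.
So we can choose a general $P$ over $K$ such that $X \cap P$ has a point over every real closure;
for a number field we use weak approximation on the Grassmannian.
The proof of Theorem~\ref{thm:main} gives a regular map $T$ for the equations of $X \cap P$,
with $Q$ dividing every $f_i \circ T$.
This map is also regular for the equations of $X$, and Theorem~\ref{thm:criterion} applies.
\end{proof}

\begin{remark}
(i) Unirationality cannot be replaced by rationality or stable rationality.
For even $d \ge 4$, a general small real perturbation of
$\prod_{j=1}^{d/2} (x_1^2 + \cdots + x_n^2 - j x_0^2)$
defines a smooth hypersurface whose real locus consists of $d/2$ spheres.
Since this locus is disconnected, the hypersurface is not stably rational over $\R$.
(ii) The bound in Theorem~\ref{thm:main}~(i) has the same shape as the complex bound of~\cite{BR21}.
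We have not tried to optimize it, and we have not computed $n_{\Q}$.
\end{remark}

\section{Hilbert identities and Fermat hypersurfaces} \label{sect6}

For the hypersurface (\ref{eq:Fermat}), a single Hilbert identity
replaces both Section~4 and the circle method.
Let $g(d)$ be the least integer such that every positive integer is a sum of
at most $g(d)$ positive $d$th powers~\cite{H09}.
Since $a/b = a b^{d-1}/b^d$, every positive rational number is a sum of
at most $g(d)$ $d$th powers of positive rational numbers.

\begin{theorem}
\label{thm:Fermat}
Let $d$ be even, let $k = k_d$ be computed with $r = 1$, and put
\[
M = \binom{k+d-2}{d-1} + \binom{k+d-1}{d}.
\]
Then the hypersurface (\ref{eq:Fermat}) is $\R$-unirational for $n \ge M$, and
$\Q$-unirational for $n \ge g(d) M$.
\end{theorem}
\begin{proof}
We begin with Hilbert's convexity argument (cf.~\cite{R92}).
Let $\mathcal{C} \subset \HH_d(\R^k)$ be the convex cone generated by
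the forms $\langle u, y \rangle^d$ with $u \in \Q^k$.
If $\ell$ is a nonzero linear functional that is nonnegative on $\mathcal{C}$, then
$u \mapsto \ell(\langle u, y \rangle^d)$ is a nonzero nonnegative form.
Its mean over the unit sphere is a positive multiple of $\ell(\langle y, y \rangle^{d/2})$,
so this number is positive.
Hence $\langle y, y \rangle^{d/2}$ is an interior point of $\mathcal{C}$.

Choose $s_1, \ldots, s_\Delta \in \Q^k$ such that
the forms $\langle s_j, y \rangle^{d-1}$ are a basis of $\HH_{d-1}(\Q^k)$.
For a small rational $\varepsilon > 0$, the form
$\langle y, y \rangle^{d/2} - \varepsilon \sum_j \langle s_j, y \rangle^d$ lies in $\mathcal{C}$.
By Carath\'eodory's theorem it is a positive combination of linearly independent generators of $\mathcal{C}$,
and the coefficients are then rational.
Thus $\langle y, y \rangle^{d/2}$ is a combination of at most $M$ such generators
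with positive rational coefficients.
Over $K = \R$ we write each coefficient as a $d$th power, and
over $K = \Q$ as a sum of at most $g(d)$ of them.
After adding zero terms, we obtain an identity (\ref{eq:Hilbert}) with $r_1, \ldots, r_n \in K^k$
in which the forms $\langle r_i, y \rangle^{d-1}$ span $\HH_{d-1}(K^k)$.

Let $f = x_1^d + \cdots + x_n^d - x_0^d$, and define
\[
T(y) = (2 y_1, \langle r_1, y \rangle, \ldots, \langle r_n, y \rangle).
\]
The spanning property says that $T$ is regular for $f$.
By (\ref{eq:Hilbert}) we have $f(Ty) = \langle y, y \rangle^{d/2} - (4 y_1^2)^{d/2}$, which is divisible by
$\langle y, y \rangle - 4 y_1^2$.
This quadratic form is nondegenerate and vanishes at $(1, 1, 1, 1, 0, \ldots, 0)$.
The result follows from Theorem~\ref{thm:criterion}.
\end{proof}

\begin{remark}
For $d = 4$ we have $k = 44$ and $M = 193545$.
More generally, the proof shows that (\ref{eq:Fermat}) is $K$-unirational whenever
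there is a Hilbert identity over $K$ in $k_d$ variables with $n$ terms whose
$(d-1)$st powers span all forms of degree $d-1$.
It would be interesting to know whether the thinning of cubature formulae
by orthogonal arrays and block designs, as developed in~\cite{NS},
gives shorter identities with this property.
\end{remark}

\end{document}
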